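\documentclass[a4paper]{article}
\usepackage{amsfonts}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\hh}{\mathfrak{h}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tO}{\mathsf{O}}

\title{The Weeks manifold contains no essential lamination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Calegari and Dunfield that the Weeks manifold contains no essential lamination. More generally, we show that a Dehn filling of the figure-eight sister contains an essential lamination if and only if its slope has distance at least $2$ from the degeneracy slope.
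\end{abstract}

\section{Introduction}
A lamination of a closed orientable $3$-manifold is a foliation of a nonempty closed subset by surfaces. It is essential if no leaf is a sphere or a torus bounding a solid torus, the complementary regions are irreducible, and their boundary leaves are incompressible and end-incompressible. Gabai and Oertel \cite{GO} introduced this notion as a common generalization of incompressible surfaces and Reebless foliations. An essential lamination is tight if the leaf space of its lift to the universal cover is Hausdorff.

The Weeks manifold is the closed orientable hyperbolic $3$-manifold of smallest volume \cite{GMM}. In 2003, Calegari and Dunfield \cite{CD} showed that its fundamental group has no faithful action on the circle. They deduced that it has no taut foliation, no pseudo-Anosov flow and no tight essential lamination, and they proposed that tightness can be dropped.

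\begin{conj}\label{conj}
The Weeks manifold contains no essential lamination.
\end{conj}

The known hyperbolic manifolds without essential laminations come from punctured torus bundles. For $m\le -3$, let $N_m$ be the bundle over the circle whose fiber is a one-holed torus and whose monodromy is $\left(\begin{smallmatrix} m&-1\\1&0\end{smallmatrix}\right)$. The suspension of the stable lamination determines a degeneracy slope $\delta$ on $\partial N_m$. It remains essential in the Dehn filling $N_m(\alpha)$ whenever the distance $\Delta(\alpha,\delta)$ is at least $2$; see \cite[Theorem 5.3]{GO} and \cite[Section 1]{Fenley}.

In 2003, Roberts, Shareshian and Stein \cite{RSS} found infinitely many fillings of these bundles without Reebless foliations. In 2007, by a long case analysis of group actions on trees, Fenley \cite{Fenley} proved the following theorem.

\begin{theorem}\label{fenley}
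If $m\le -4$ and $\Delta(\alpha,\delta)=1$, then $N_m(\alpha)$ contains no essential lamination.
\end{theorem}

One of Fenley's cases needs the assumption $m\neq -3$. The excluded bundle $N=N_{-3}$ is the figure-eight sister, and the Weeks manifold is one of its fillings. The Weeks manifold is not among the manifolds of Theorem \ref{fenley}, because its first homology is $\mathbf{Z}/5\oplus\mathbf{Z}/5$, while that of $N_m(\alpha)$ contains $\mathbf{Z}/(2-m)$.

In Section \ref{sec-main}, we settle the remaining case, and with it Conjecture \ref{conj}.

\begin{theorem}\label{main}
A Dehn filling $N(\alpha)$ of the figure-eight sister contains an essential lamination if and only if $\Delta(\alpha,\delta)\ge 2$. The Weeks manifold contains no essential lamination.
\end{theorem}

By \cite{GHMTY}, the Meyerhoff manifold is the unique closed orientable hyperbolic $3$-manifold of second smallest volume. It is the $5$-surgery on the figure-eight knot, so it contains an essential lamination \cite[Theorem 5.3]{GO}. This gives the following consequence.

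\begin{cor}
Among closed orientable hyperbolic $3$-manifolds that contain an essential lamination, the Meyerhoff manifold is the unique one of smallest volume, $0.9813\ldots$.
\end{cor}

Theorem \ref{main} rests on a fixed point theorem. A \emph{nested system} for a group $\Gamma$ is a $\Gamma$-invariant family of nonempty subsets of a $\Gamma$-set, called \emph{half-spaces}, with three properties.
\begin{itemize}
\item The complement $\hh^c$ of a half-space $\hh$ is a half-space.
\item For any half-spaces $\hh_1,\hh_2$, one of $\hh_1\cap\hh_2$, $\hh_1\cap\hh_2^c$, $\hh_1^c\cap\hh_2$, $\hh_1^c\cap\hh_2^c$ is empty.
\item No element of $\Gamma$ takes a half-space to its complement.
\end{itemize}
An \emph{orientation} is a family of pairwise intersecting half-spaces that contains one member of each pair $\{\hh,\hh^c\}$. As in Sageev's construction \cite{Sageev}, orientations play the role of the points and ends of a tree. No invariant metric on this tree is assumed.

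In Section \ref{sec-fixed}, we prove the following statement.

\begin{theorem}\label{fixed}
If $\Delta(\alpha,\delta)=1$, then every nested system for $\pi_1(N(\alpha))$ has an invariant orientation.
\end{theorem}

Our strategy comes from Nie's proof \cite{Nie} that large surgeries on the $(-2,3,2s+1)$-pretzel knots are not left-orderable, which builds on Jun \cite{Jun} and Nakae \cite{Nakae}. After filling, the peripheral subgroup is generated by a single element $k$, which is also used in \cite{RSS,Fenley}. Nie evaluates the relations at a fixed point of $k$ to get a global fixed point, and otherwise turns them into a chain of inequalities that cannot close up. On a tree with its ends added, $k$ always has a fixed point $p$. Rooting the tree at $p$ gives a partial order, and we run the chains of inequalities on the branch points between translates of $p$.

We organize these inequalities on the cusp link of the ideal triangulation of Floyd and Hatcher \cite{FH}. They are an order-theoretic version of Tollefson's matching equations for normal quadrilaterals \cite{Tollefson}. For related uses of normal surfaces, see \cite{Brittenham} for essential laminations and \cite{Tillmann} for isometric actions on trees. The proof below does not rely on these works or on computer calculations.

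\section{The Proof of Theorem \ref{main}}\label{sec-main}

\subsection{The groups}
Let $F$ be the free group on $y_0,y_1$, and let $c=y_0^{-1}y_1^{-1}y_0y_1$. Define $y_i$ for all $i\in\mathbf{Z}$ by the first equation below. Then $y_i^{-1}y_{i+1}^{-1}y_iy_{i+1}$ is inverted when $i$ increases by one, which gives the second equation:
\begin{equation}\label{fib}
y_{i+1}y_i=y_{i+2},\qquad y_iy_{i+1}=y_{i+2}\,c^{(-1)^i}.
\end{equation}
Put $\theta(y_i)=c^{-1}y_{i+2}^{-1}$ for even $i$ and $\theta(y_i)=y_{i+2}^{-1}c$ for odd $i$. By \eqref{fib}, we have $\theta(y_{i+1})\theta(y_i)=\theta(y_{i+2})$, so $\theta$ defines an endomorphism of $F$. It fixes $c$ and is onto, so it is an automorphism. On homology it is $-\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, which is conjugate to the monodromy of $N$. Hence $\pi_1(N)$ is obtained from $F$ by adding a generator $t$ with
\begin{equation}\label{mon}
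tc=ct,\qquad ty_it^{-1}=\begin{cases}c^{-1}y_{i+2}^{-1}&\text{if $i$ is even,}\\ y_{i+2}^{-1}c&\text{if $i$ is odd,}\end{cases}
\end{equation}
and the peripheral subgroup is $\langle t,c\rangle$. Let $k=t^2c$. Then $t,k$ is a basis of this subgroup, and the slopes at distance one from $k$ are $tk^{-n}$ for $n\in\mathbf{Z}$. Let $\Gamma_n$ be the fundamental group of $N(tk^{-n})$, that is, the quotient of $\pi_1(N)$ by the relation
\begin{equation}\label{fill}
t=(t^2c)^n.
\end{equation}

In Section \ref{sec-fixed}, we prove Theorem \ref{fixed} in the following form. We will see in Section \ref{sec-end} that $k$ is the slope $\delta$.

\begin{theorem}\label{fixed-n}
For every $n\in\mathbf{Z}$, every nested system for $\Gamma_n$ has an invariant orientation.
\end{theorem}

We also need a presentation with two generators.

\begin{lemma}\label{pres}
We have $\pi_1(N)=\langle u,v\mid uv^2u^2\cdot vu^2v^2\rangle$, where $t=uv^2u^2$ and $k=v^{-1}u$.
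\end{lemma}
\begin{proof}
The relations \eqref{mon} with $i=0,1$ define $\pi_1(N)$. Introduce $u$ and $v$ by $y_0=tu^{-1}$ and $u^2=tvut$. The relation with $i=0$ reads $ty_0t^{-1}=(y_0y_1)^{-1}$, and it eliminates $y_1=u^2t^{-2}=tvut^{-1}$. Then $y_2=tv$ and $c=y_2^{-1}y_0y_1=v^{-1}ut^{-2}$, so $k=v^{-1}u$. The relation with $i=1$ reads $y_2y_1ty_1t^{-1}=c$. It becomes $tvu^2vut^{-2}=v^{-1}ut^{-2}$, that is, $t^{-1}=vu^2v^2$. Substituting this into $t^{-1}u^2t^{-1}=vu$ gives the stated relator.
\end{proof}

\subsection{Actions on the line}
The next lemma is known; see \cite{RSS}. We include a short proof in the manner of \cite{Nie}.

\begin{lemma}\label{line}
Every order-preserving action of $\Gamma_n$ on a totally ordered set is trivial.
\end{lemma}
\begin{proof}
Otherwise $\Gamma_n$ has a nontrivial left-orderable quotient. The dynamic realization then gives an orientation-preserving action of $\Gamma_n$ on $\mathbf{R}$ with no global fixed point \cite[Chapter 2]{CR}.

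Suppose $kx=x$. Then $ux=vx$. The relator in Lemma \ref{pres} is a positive word, so it cannot fix $x$ if $u$ and $v$ both move $x$ up or both move it down. Hence $x$ is a global fixed point, which is impossible. After reversing $\mathbf{R}$ if necessary, we may assume $kx>x$, and so $ux>vx$, for all $x$. We now compare homeomorphisms pointwise.

We have $k^{-n}=t^{-1}=vu^2v^2<vu^3v$, and $vu^3v$ is conjugate to $t=k^n$. This forces $n\ge 1$. The word $v^2uvu$ is conjugate to $uv^2uv=tk^{-1}=k^{n-1}$. Hence
$$\mathrm{id}\le v^2uvu<vu^2vu=t^{-1}k=k^{1-n}\le \mathrm{id},$$
a contradiction.
\end{proof}

\subsection{Laminations}
We quote the following result of Gabai and Oertel \cite[Section 6]{GO}; see also \cite{GK}.

\begin{theorem}\label{GO}
If a closed orientable $3$-manifold $M$ contains an essential lamination, then its universal cover $\widetilde M$ is homeomorphic to $\mathbf{R}^3$, and every leaf of the lifted lamination is a properly embedded plane.
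\end{theorem}

\begin{lemma}\label{lam}
A closed orientable $3$-manifold $M$ with $\pi_1(M)\cong\Gamma_n$ contains no essential lamination.
\end{lemma}
\begin{proof}
Suppose it contains one. Let $\Lambda$ be a minimal sublamination, and let $\widetilde\Lambda$ be its lift to $\widetilde M$. No leaf of $\widetilde\Lambda$ is $\Gamma_n$-invariant. Indeed, $H_3(\Gamma_n;\mathbf{Z}/2)\neq 0$, so $\Gamma_n$ cannot act freely and properly on a plane.

Each leaf of $\widetilde\Lambda$ has two open sides, and their complements are its two closed sides. For two distinct leaves, some closed side of one is disjoint from some closed side of the other. The open and closed sides of all leaves therefore form a nested system. Its third property holds because no side is both open and closed. By Theorem \ref{fixed-n}, there is an invariant orientation $\xi$.

The two open sides of a leaf cannot both lie in $\xi$. At most one leaf has both closed sides in $\xi$, and such a leaf would be invariant. So every leaf has exactly one closed side that is not in $\xi$. Let $\mathcal{E}$ be the invariant family of these closed sides. The complements of any two members of $\mathcal{E}$ intersect, so the two members are disjoint or one contains the other.

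Let $U$ be the union of the interiors of the members of $\mathcal{E}$. Then $\widetilde\Lambda\setminus U$ is a closed invariant union of leaves. By minimality, either $\widetilde\Lambda\cap U=\emptyset$ or $\widetilde\Lambda\subset U$.

Suppose $\widetilde\Lambda\cap U=\emptyset$. Then the members of $\mathcal{E}$ are pairwise disjoint, and every leaf is isolated on at least one side. A local transversal thus meets $\Lambda$ in a countable compact set, which has an isolated point. By minimality all leaves are isolated, and $\Lambda$ is a closed surface. The quotient of any $E\in\mathcal{E}$ by its stabilizer is then a compact $3$-manifold $Y$. The plane $\partial E$ is contractible, and so is $E$, by the van Kampen and Mayer--Vietoris theorems. Hence $\partial Y\to Y$ is a homotopy equivalence. This is impossible, since it kills the $\mathbf{Z}/2$ fundamental class of $\partial Y$.

Suppose $\widetilde\Lambda\subset U$. Fix $E_0\in\mathcal{E}$. The members of $\mathcal{E}$ containing $E_0$ form a chain $\mathcal{C}$; let $W$ be their union. Any member of $\mathcal{E}$ that meets $W$ is contained in a member of $\mathcal{C}$. So every point of $\widetilde\Lambda$ has a neighborhood that lies in $W$ or misses $W$. The same holds for a point outside $\widetilde\Lambda$, using a ball that misses $\widetilde\Lambda$. Therefore $W=\widetilde M$, and every member of $\mathcal{E}$ lies in a member of $\mathcal{C}$.

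We now order $\Gamma_n$ by germs at the end of $\mathcal{C}$, as is done for foliations with one-sided branching in \cite{Zhao}. Choose an ultrafilter on $\mathcal{C}$ that contains the set $\{E\in\mathcal{C}:E\supset E_1\}$ for each $E_1\in\mathcal{C}$. Write $g\preceq g'$ if $gE\subset g'E$ for almost all $E\in\mathcal{C}$. For each $g$, the set $gE$ contains $E_0$ for almost all $E$. So $\preceq$ is a total preorder, and it is left-invariant. By Lemma \ref{line}, the action on its equivalence classes is trivial. Hence $uE=E=vE$ for some $E\in\mathcal{C}$, and the leaf $\partial E$ is invariant, a contradiction.
\end{proof}

\subsection{The slopes and the Weeks manifold}\label{sec-end}
A filling $N(\alpha)$ with $\Delta(\alpha,\delta)\ge 2$ contains an essential lamination, as recalled in the introduction. So Lemma \ref{lam} gives $\Delta(tk^{-n},\delta)\le 1$ for all $n$, which forces $\delta$ to be the slope $k$. Thus Lemma \ref{lam} covers all slopes at distance one from $\delta$, and Theorem \ref{fixed} is the same statement as Theorem \ref{fixed-n}. By Lemma \ref{pres}, the group $\pi_1(N(\delta))$ is $\mathbf{Z}/10$, so $N(\delta)$ contains no essential lamination by Theorem \ref{GO}.

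The fundamental group of the Weeks manifold has the presentation \cite[Section 9]{CD}
$$\langle a,b\mid ababab^{-1}a^2b^{-1},\ bababa^{-1}b^2a^{-1}\rangle.$$
Put $a=uv$ and $b=v$. The first relator becomes $uv^2uv^2u^2vu$, a cyclic permutation of the relator in Lemma \ref{pres}. The second becomes $vuv^2uvu^{-1}vu^{-1}$, which is conjugate to $uv^2uv(u^{-1}v)^2=tk^{-3}$. So this group is $\Gamma_3$, and Lemma \ref{lam} applies. This proves Theorem \ref{main}, given Theorem \ref{fixed-n}.

\section{The Proof of Theorem \ref{fixed}}\label{sec-fixed}

We prove the theorem in the form of Theorem \ref{fixed-n}. Fix a nested system for $\Gamma=\Gamma_n$. From now on we call its orientations \emph{points}. A point that contains a half-space $\hh$ also contains every half-space larger than $\hh$.

\subsection{Rooting the tree at a fixed point of $k$}

\begin{lemma}\label{root}
The element $k$ fixes a point.
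\end{lemma}
\begin{proof}
By Zorn's lemma, there is a maximal $k$-invariant family $\xi$ of pairwise intersecting half-spaces. Suppose that neither $\hh$ nor $\hh^c$ is in $\xi$. If one of them contained a member of $\xi$, it would meet every member of $\xi$ and every one of its own translates under $\langle k\rangle$, contradicting maximality. So both meet every member of $\xi$.

By maximality again, $\hh\cap k^r\hh=\emptyset$ and $\hh^c\cap k^s\hh^c=\emptyset$ for some $r,s$. Then $k^{\pm r}\hh\subset\hh^c\subset k^{\pm s}\hh$. The inclusion $k^{-r}\hh\subset k^{-s}\hh$ gives $k^s\hh\subset k^r\hh$. Hence $k^r\hh=\hh^c$, which is not allowed.
\end{proof}

Fix such a point $p$. By \eqref{fill}, both $t$ and $c$ are powers of $k$, so they fix $p$. For points $x,w$, put
$$x\wedge w=(x\cap w)\setminus p.$$
This set of half-spaces represents the common part of the segments from $p$ to $x$ and from $p$ to $w$. We write $<$ for proper inclusion of such sets.

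\begin{lemma}\label{tree}
Let $x,w,w'$ be points.
\begin{enumerate}
\item[(a)] Two of the sets $x\wedge w$, $x\wedge w'$, $w\wedge w'$ are equal and contained in the third.
\item[(b)] If $g\in\Gamma$ satisfies $gx=p$, then $x\wedge w<x\wedge w'$ if and only if $gp\wedge gw>gp\wedge gw'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two half-spaces in $x\setminus p$ intersect, and so do their complements. Hence $x\setminus p$ is a chain under inclusion. The sets $x\wedge w$ and $x\wedge w'$ are upward closed in this chain, so one contains the other. By symmetry, any two of the three sets in (a) are comparable. The intersection of any two of them is the intersection of all three, and (a) follows.

The map $\hh\mapsto(g\hh)^c$ is a bijection from $x\setminus p$ to $gp\setminus p$. It takes $x\wedge w$ to the complement of $gp\wedge gw$ in $gp\setminus p$, and likewise for $w'$. This gives (b).
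\end{proof}

The \emph{median} of three points is the set of half-spaces that belong to at least two of them. It is a point, and the median of $p,x,w$ depends only on $x\wedge w$.

\subsection{The link of the cusp}
Let $V=\{(i,q)\in\mathbf{Z}^2: i\equiv q \bmod 2\}$. For $\omega=(j,q)\in V$ and $\varepsilon=(-1)^j$, the six neighbors of $\omega$ are
\begin{align*}
\omega_1&=(j-2,q), & \omega_2&=(j-1,q-\varepsilon), & \omega_3&=(j+1,q-\varepsilon),\\
\omega_4&=(j+2,q), & \omega_5&=(j+1,q+\varepsilon), & \omega_6&=(j-1,q+\varepsilon).
\end{align*}
These subscripts are read modulo $6$. The triangles $T_r(\omega)=\{\omega,\omega_r,\omega_{r+1}\}$ tile the plane. We assign a point $z(\omega)$ to each vertex by
\begin{align*}
z(i,0)&=y_ip, & z(i,-2)&=y_i^{-1}p && \text{for even } i,\\
z(i,-1)&=y_ip, & z(i,1)&=y_i^{-1}p && \text{for odd } i,
\end{align*}
and by the rule $z(i,q+4)=c^{-1}z(i,q)$. Applying \eqref{mon} to these four formulas gives $t\,z(i,q)=z(i+2,q+2)$. Hence $k\,z(i,q)=z(i+4,q)$, and \eqref{fill} yields
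\begin{equation}\label{period}
z(i+2a,q+2)=z(i,q),\qquad\text{where } a=1-2n \text{ is odd.}
\end{equation}

The next lemma compares the two ends of an edge of the ideal triangulation.

\begin{lemma}\label{flip}
Let $\omega\in V$ and $\omega'=\omega\pm(0,2)$. There is $g\in\Gamma$ such that $g\,z(\omega)=p$, $gp=z(\omega')$, and $g\,z(\omega_r)=z(\omega'_{3-r})$ for all $r$.
\end{lemma}
\begin{proof}
By taking inverses and multiplying by powers of $c$ on either side, we reduce to the case where $\omega$ is $(j,0)$ or $(j,-1)$ and $\omega'=\omega-(0,2\varepsilon)$. Then $z(\omega)=y_jp$ and $z(\omega')=y_j^{-1}p$, and the neighbors are as follows.
$$\begin{array}{c|cccccc}
r&1&2&3&4&5&6\\\hline
z(\omega_r)&y_{j-2}p&y_{j-1}p&y_{j+1}p&y_{j+2}p&y_{j+1}^{-1}p&y_{j-1}^{-1}p\\[2pt]
z(\omega'_r)&y_{j-2}^{-1}p&c^{\varepsilon}y_{j-1}^{-1}p&c^{\varepsilon}y_{j+1}^{-1}p&y_{j+2}^{-1}p&y_{j+1}p&y_{j-1}p
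\end{array}$$
The element $g=y_j^{-1}$ works, because \eqref{fib} gives
\begin{align*}
y_j^{-1}y_{j-2}&=c^{\varepsilon}y_{j-1}^{-1}, & y_j^{-1}y_{j-1}&=y_{j-2}^{-1}, & y_j^{-1}y_{j+1}&=y_{j-1},\\
y_j^{-1}y_{j+2}&=y_{j+1}c^{-\varepsilon}, & y_j^{-1}y_{j+1}^{-1}&=y_{j+2}^{-1}, & y_j^{-1}y_{j-1}^{-1}&=c^{\varepsilon}y_{j+1}^{-1}.\qedhere
\end{align*}
\end{proof}

The \emph{height} of an edge $\{\omega,\eta\}$ of the tiling is $z(\omega)\wedge z(\eta)$. We write $H_r(\omega)=z(\omega)\wedge z(\omega_r)$.

\subsection{Types of triangles}
A vertex $\omega$ of a triangle $\{\omega,\eta,\zeta\}$ is its \emph{partner} if some half-space belongs to $z(\eta)$ and $z(\zeta)$ but to neither $p$ nor $z(\omega)$. By Lemma \ref{tree}(a), this holds exactly when the edge opposite $\omega$ is strictly higher than the other two, which then have equal heights. So a triangle has at most one partner. If it has none, its three heights are equal.

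Each triangle lies in a strip between two lines with second coordinates $q$ and $q+1$. We call the strip odd or even according to the parity of $q$. The first coordinates of the vertices of the triangle are three consecutive integers. Its \emph{level} is the least of them in an odd strip, and the middle one in an even strip. For $\omega=(j,q)$, the triangles $T_1(\omega),T_2(\omega),T_3(\omega)$ lie in an odd strip and have levels $j-2,j-1,j$. The triangles $T_4(\omega),T_5(\omega),T_6(\omega)$ lie in an even strip and have levels $j+1,j,j-1$.

A triangle with no partner has \emph{type} $\tO$. Otherwise it has type $\tA$, $\tB$ or $\tC$, according as the first coordinate of the partner minus the level is $0$, $1$ or $2$ modulo $3$.

\begin{lemma}\label{types}
All triangles of level $j$ have the same type $\sigma_j$, and $\sigma_{j+2}=\sigma_j$.
\end{lemma}
\begin{proof}
The element $g$ of Lemma \ref{flip} takes the four points $p,z(\omega),z(\omega_r),z(\omega_{r+1})$ to $z(\omega'),p,z(\omega'_{3-r}),z(\omega'_{2-r})$, in this order. It preserves any splitting of them into two pairs by a half-space. So $T_r(\omega)$ has partner $\omega$, $\omega_r$ or $\omega_{r+1}$ exactly when $T_{2-r}(\omega')$ has partner $\omega'$, $\omega'_{2-r}$ or $\omega'_{3-r}$, respectively.

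For $r=1$, this shows that $T_1(\omega)$ and $T_1(\omega')$ have the same type. Every triangle in an odd strip has the form $T_1(\omega)$, so in odd strips the type depends only on the level. For $r=2$, it shows that $T_2(\omega)$ and $T_6(\omega')$, which have the same level, have the same type. Every triangle in an even strip has the form $T_6(\omega')$. Finally, $t$ fixes $p$ and translates $V$ by $(2,2)$, so $\sigma_{j+2}=\sigma_j$.
\end{proof}

We have $H_{r+1}(\omega)>H_r(\omega)$ if the partner of $T_r(\omega)$ is $\omega_r$, and $H_{r+1}(\omega)<H_r(\omega)$ if it is $\omega_{r+1}$. Otherwise the two heights are equal. The table records these three outcomes as $+$, $-$ and $0$.
\begin{equation}\label{table}
\begin{array}{c|cccccc}
\text{type of }T_r(\omega)&r=1&r=2&r=3&r=4&r=5&r=6\\\hline
\tA&+&+&0&-&0&+\\
\tB&-&0&+&+&+&0\\
\tC&0&-&-&0&-&-\\
\tO&0&0&0&0&0&0
\end{array}
\end{equation}
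At a vertex $\omega=(j,q)$, we read the columns with odd $r$ in the row $\sigma_j$, and those with even $r$ in the row $\sigma_{j+1}$.

\begin{lemma}\label{cases}
We may assume that $(\sigma_0,\sigma_1)$ is $(\tO,\tO)$, $(\tA,\tA)$ or $(\tC,\tA)$.
\end{lemma}
\begin{proof}
The chain $H_1,\ldots,H_6,H_1$ closes up, so a $+$ occurs in it if and only if a $-$ does. By \eqref{table}, this excludes the values $(\tA,\tB)$, $(\tA,\tO)$, $(\tO,\tB)$, $(\tC,\tC)$ and $(\tC,\tO)$ of $(\sigma_j,\sigma_{j+1})$, for $j$ of either parity. The unordered pair $\{\sigma_0,\sigma_1\}$ is therefore one of $\{\tO,\tO\}$, $\{\tA,\tA\}$, $\{\tB,\tB\}$, $\{\tA,\tC\}$, $\{\tB,\tC\}$.

So far we have used only that the elements $y_i,c,t$ generate $\Gamma$ and satisfy \eqref{fib}, \eqref{mon} and \eqref{fill} for some integer $n$. Direct substitution shows that the following two systems have the same properties, with $n$ replaced by $1-n$:
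\begin{align*}
y_i'&=y_{i+1}, & c'&=c^{-1}, & t'&=tc;\\
y_i''&=\begin{cases}y_{1-i}^{-1}&\text{if $i$ is even,}\\ y_{1-i}\,c&\text{if $i$ is odd,}\end{cases} & c''&=c, & t''&=t^{-1}c^{-1}.
\end{align*}
Here $k'=k$ and $k''=k^{-1}$, so we may keep the point $p$.

The type $\sigma_j$ can be read from the triangle carrying the points $y_jp$, $y_{j+1}p$, $y_{j+2}p$. It is $\tA$, $\tB$ or $\tC$ according as the first, second or third of these is at the partner. So the first substitution interchanges $\sigma_0$ and $\sigma_1$. The points $y''_jp$, $y''_{j+1}p$, $y''_{j+2}p$ are those at the vertices with first coordinates $1-j$, $-j$, $-1-j$ of a triangle in the strip $0\le q\le 1$ of the original tiling. This triangle has level $-j$. So the second substitution interchanges $\tA$ and $\tB$ in both $\sigma_0$ and $\sigma_1$, and it preserves $\tC$. The lemma follows.
\end{proof}

\subsection{The three cases}

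\begin{lemma}\label{OO}
If $(\sigma_0,\sigma_1)=(\tO,\tO)$, then $\Gamma$ fixes a point.
\end{lemma}
\begin{proof}
All edges have the same height. So the median $o$ of $p,z(\omega),z(\eta)$ is the same for all edges $\{\omega,\eta\}$. The element $t$ permutes these triples. By the proof of Lemma \ref{flip}, each $y_j^{-1}$ takes one of these triples to another. Hence $o$ is fixed by a generating set of $\Gamma$.
\end{proof}

\begin{lemma}\label{AA}
The case $(\sigma_0,\sigma_1)=(\tA,\tA)$ does not occur.
\end{lemma}
\begin{proof}
By \eqref{table}, at every vertex we have
$$H_5=H_6<H_1<H_2<H_3=H_4.$$
The edges crossing the strip $0\le q\le 1$ form a zigzag, and two consecutive ones have heights $H_5$ and $H_6$ at their common vertex. So they all have the same height $D$. Every other edge at a vertex of the line $q=1$ has height greater than $D$.

Walk from $(1,1)$ to $(2a-1,1)$ along this line, and then step to $(2a,2)$. Applying Lemma \ref{tree}(a) at each step, we get $z(1,1)\wedge z(2a,2)>D$. But $z(2a,2)=z(0,0)$ by \eqref{period}, and $z(1,1)\wedge z(0,0)=D$. This is a contradiction.
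\end{proof}

\begin{lemma}\label{CA}
The case $(\sigma_0,\sigma_1)=(\tC,\tA)$ does not occur.
\end{lemma}
\begin{proof}
Call a vertex even or odd according to the parity of its coordinates. By \eqref{table}, we have
\begin{align}
&H_1=H_2<H_3>H_4>H_5>H_6<H_1 &&\text{at even vertices,}\label{even}\\
&H_1<H_3=H_4=H_5=H_6<H_2 &&\text{at odd vertices.}\label{odd}
\end{align}
For an even vertex $(j,q)$, put $f(j,q)=H_1(j,q)=H_2(j,q)$. Then $H_4(j,q)=f(j+2,q)$. By \eqref{odd}, the edges from the odd vertex $(j+1,q+1)$ to $(j,q)$, $(j+2,q)$ and $(j+2,q+2)$ have the same height. The last of these heights is $H_2(j+2,q+2)$. Hence
$$H_5(j,q)=f(j+2,q+2),\qquad H_6(j,q)=f(j,q+2).$$

Since $H_6<H_5$ in \eqref{even}, the function $f$ is strictly increasing in $j$. So $H_1<H_4$ at every even vertex. By Lemma \ref{flip} and Lemma \ref{tree}(b), it follows that $H_2>H_5$ at every even vertex. Together with \eqref{period}, this gives
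$$f(j+2,q+2)<f(j,q)=f(j+2a,q+2).$$
So $a>1$. Since $a$ is odd, we have $a\ge 3$, and therefore $f(j+4,q+2)<f(j,q)$.

At the vertex $(j+2,q)$, the edge to $(j+3,q+1)$ has height $f(j+4,q+2)$, and the edge to $(j,q)$ has the greater height $f(j+2,q)$. By Lemma \ref{tree}(a),
\begin{equation}\label{key}
z(j,q)\wedge z(j+3,q+1)=f(j+4,q+2)<f(j,q)
\end{equation}
for every even vertex $(j,q)$.

We use \eqref{key} at $(0,0)$ and at $(0,-2)$, which are the two ends of one ideal edge. Writing $f(0,0)=H_2(0,0)$ and $f(0,-2)=H_1(0,-2)$, we obtain
$$y_0p\wedge y_3^{-1}p<y_0p\wedge y_{-1}p,\qquad y_0^{-1}p\wedge y_3p<y_0^{-1}p\wedge y_{-2}^{-1}p.$$
Apply Lemma \ref{tree}(b) with $g=y_0^{-1}$ to the first inequality. Since $y_0^{-1}y_{-1}=y_{-2}^{-1}$, the result combines with the second inequality to give
$$y_0^{-1}p\wedge y_0^{-1}y_3^{-1}p>y_0^{-1}p\wedge y_{-2}^{-1}p>y_0^{-1}p\wedge y_3p.$$
So some half-space belongs to $y_0^{-1}p$ and $y_0^{-1}y_3^{-1}p$, but to neither $p$ nor $y_3p$. Let $\hh$ be its image under $y_2$. By \eqref{fib}, we have $y_2y_0^{-1}=y_1$, $y_1y_3^{-1}=y_2^{-1}$ and $y_2y_3p=y_4p$. Thus $\hh$ belongs to $y_1p$ and $y_2^{-1}p$, but to neither $y_2p$ nor $y_4p$.

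For the odd vertex $\eta=(3,-1)$, these four points are $z(\eta_1)$, $z(\eta_6)$, $z(\eta_2)$ and $z(\eta_3)$, in this order. We finish with \eqref{odd} and Lemma \ref{tree}(a). If $\hh\notin p$, then
$$\hh\in z(\eta_1)\wedge z(\eta_6)=H_1(\eta)\subset H_2(\eta)\subset z(\eta_2),$$
which is false. If $\hh\in p$, then
$$\hh^c\in z(\eta_2)\wedge z(\eta_3)=H_3(\eta)=H_6(\eta)\subset z(\eta_6),$$
which is also false.
\end{proof}

By Lemmas \ref{cases}, \ref{OO}, \ref{AA} and \ref{CA}, the group $\Gamma_n$ fixes a point. This completes the proofs of Theorems \ref{fixed-n}, \ref{fixed} and \ref{main}.

\end{document}
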